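# Critical exponents of kernels and images, and rigidity of rank one transformation groups

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction and discussion of the main results
2. Discrete groups of isometries of CAT(−1) spaces
3. Principal bundles and cocycle rigidity
4. Harmonic functions and the bottom of the spectrum
5. Proofs of Theorems 1.1 and 1.2
6. Reflection groups: Proof of Theorem 1.3
7. Further remarks and related questions

## 1. Introduction and discussion of the main results

I. *Introduction.* Lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ need not be superrigid, and some of them surject onto free groups. A quantitative form of rigidity survives, expressed through the critical exponent $\delta$. Bourdon [Bo], Yue [Yu] and Besson–Courtois–Gallot [BCG] showed, under various hypotheses, that a faithful discrete representation of a uniform lattice cannot lower this exponent, and preserves it only in the totally geodesic case (see also [DK]). Shalom [Sh] extended the inequality to all lattices, and then generalized it in two directions.

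The first concerns an epimorphism $\varphi:\Gamma\to\Lambda$, with kernel $N$, from a lattice onto a discrete subgroup of $\mathrm{SO}(m,1)$ or $\mathrm{SU}(m,1)$. By [Sh, Theorem 1.4],

$$\delta(\Gamma)\le \max\Big\{\delta(N),\frac{\delta(\Gamma)}2\Big\}+\max\Big\{\frac{\delta(\Lambda)}2,1\Big\}.\tag{1}$$

Shalom asked whether this bound is tight, and conjectured that equality holds only when $\varphi$ extends to the ambient group [Sh, §1.II, §8.3]. He proved strict inequality for $\delta(\Lambda)<2$, apart from low dimensions. The second direction bounds from below the exponent of the fundamental group of a compact manifold on which the ambient group acts. There the case of equality was left unanalyzed, and the main application required geometric finiteness.

In this paper we replace (1) by a stronger inequality, which has the optimal order of magnitude near the injective case. We prove Shalom's conjecture, determine the case of equality for fundamental groups, and remove the geometric finiteness assumption. The target may be any proper CAT(−1) space.

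II. *Statement of the main results.* Throughout, $X$ is a rank one symmetric space of noncompact type, other than the real hyperbolic plane, with maximal sectional curvature $-1$. We write $G$ for a connected simple Lie group with finite center whose symmetric space is $X$, and $Q$ for the volume growth exponent of $X$. Thus $Q=n-1$ for $\mathrm{SO}(n,1)$, $Q=2n$ for $\mathrm{SU}(n,1)$, and always $Q\ge2$. A *lattice* $\Gamma$, uniform or not, is taken in $\mathrm{Isom}(X)^0$; it has $\delta(\Gamma)=Q$. Finally, $\Lambda$ is a discrete group of isometries of a proper CAT(−1) space $Y$ with origin $o$, and

$$\delta(\Lambda)=\inf\Big\{s\ \Big|\ \sum_{\lambda\in\Lambda}e^{-sd(o,\lambda o)}<\infty\Big\}.$$

1.1 THEOREM. *Let $X$ be a real or complex hyperbolic space, and let $\varphi:\Gamma\to\Lambda$ be an epimorphism with kernel $N$. If $\delta(\Lambda)<Q$, then*

$$\delta(N)\ \ge\ \min\Big\{Q-1,\ \frac{Q+\sqrt{Q\,(Q-\delta(\Lambda))}}2\Big\},\tag{2}$$

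*and $\delta(N)>Q-1$ whenever $\delta(\Lambda)<4-4/Q$. In the complex case one has moreover, with $p=\max\{\delta(\Lambda),2\}$,*

$$\delta(N)\,(Q-\delta(N))\ \le\ \begin{cases}p,&p\le4,\\ p+\dfrac{p(p-4)}{4(p-2)}(Q-2),&p\ge4.\end{cases}\tag{3}$$

For $2<\delta(\Lambda)<Q$, inequality (1) reads $\delta(N)\ge Q-\delta(\Lambda)/2$, and (2) is strictly stronger on this whole range. For example, if $Q=100$ and $\delta(\Lambda)=75$, the bound rises from $62.5$ to $75$.

1.2 THEOREM. *Let $X$ be a real or complex hyperbolic space. Inequality (1) holds for every epimorphism $\varphi:\Gamma\to\Lambda$, and it is an equality if and only if there is a $\varphi$-equivariant isometric embedding $X\to Y$.*

For symmetric $Y$, the last condition is the usual meaning of "$\varphi$ extends", in which one allows a commuting homomorphism into a compact group. So Theorem 1.2 confirms Shalom's conjecture.

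As $\delta(\Lambda)$ approaches $Q$, the excess $\delta(N)-Q/2$ guaranteed by (1) is linear in $Q-\delta(\Lambda)$, while (2) gives its square root. The square root is the true order.

1.3 THEOREM. *For each $n\ge4$ there are a constant $C$, uniform lattices $\Gamma_q<\mathrm{SO}(n,1)$, and epimorphisms onto convex cocompact groups $\Lambda_q<\mathrm{SO}(n,1)$ with kernels $N_q$, such that $\delta(\Lambda_q)<Q$, $\delta(\Lambda_q)\to Q$, and*

$$\delta(N_q)\le \frac Q2+C\sqrt{Q-\delta(\Lambda_q)}.$$

We do not determine the best constant for lattices; see §7.1.

We turn to transformation groups. A *$\Lambda$-bundle* is a standard $\sigma$-finite measure space $(\tilde M,\mu)$ with commuting measure-preserving Borel actions of $G$ and $\Lambda$, where $\Lambda$ acts freely with a Borel fundamental domain $M$ of measure one. Put $\pi(\omega)=\lambda$ for $\omega\in\lambda M$. Assume that $\Lambda$ is finitely generated, and let $L(g,\omega)$ be the word length of $\pi(\omega)^{-1}\pi(g\omega)$. The bundle is *integrable* if $\int_M L(g,\cdot)\,d\mu$ is locally bounded in $g$. It is *proper* if almost all of $\tilde M$ is covered by countably many Borel sets $B$ for which $\{g\mid gB\cap B\ne\emptyset\}$ is relatively compact.

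1.4 THEOREM. *Let $X$ be arbitrary, and let $\tilde M$ be an integrable proper $\Lambda$-bundle. Then $\delta(\Lambda)\ge Q$. If equality holds, then $\Lambda$ preserves an isometric copy $W\subset Y$ of $X$, and acts on it as a lattice, with finite kernel. Moreover, there is then a measurable family of isometries $\Psi_\omega:X\to W$ such that, almost everywhere,*

$$\Psi_{\lambda\omega}=\lambda\circ\Psi_\omega,\qquad \Psi_{g\omega}=\Psi_\omega\circ g^{-1}.$$

1.5 COROLLARY. (i) *If a lattice $\Gamma$ is isomorphic to $\Lambda$, then $\delta(\Lambda)\ge Q$, with equality only if there is an equivariant isometric embedding $X\to Y$.*

(ii) *Let $\mathrm{SO}(n,1)$, $n\ge3$, act nontrivially and real analytically on a compact manifold, preserving a volume and a rigid analytic geometric structure. If the fundamental group is isomorphic to $\Lambda$, then either $\delta(\Lambda)>n-1$, or $\Lambda$ is a finite extension of a lattice in $\mathrm{Isom}(X)$. In particular, every discrete embedding of the fundamental group in $\mathrm{SO}(n,1)$ has a lattice as its image.*

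(iii) *$\mathrm{Isom}(X)$ is $1$-taut in the sense of [BFS]. Hence a finitely generated group which is $L^1$-measure equivalent to a lattice is, modulo a finite normal subgroup, a lattice in $\mathrm{Isom}(X)$.*

The last assertion of (ii) is [Sh, Corollary 1.3(ii)] without geometric finiteness. The closest predecessor of Theorem 1.4 is the cocycle version of Mostow rigidity due to Bader, Furman and Sauer [BFS], which is (iii) for real hyperbolic spaces. They obtain the quaternionic and octonionic cases under an $L^2$ hypothesis, and list the complex case as open.

III. *The approach.* Our starting point is the familiar observation that visual distance defines on $\Lambda$ a nontrivial function with gradient in $\ell^p$, for $p>\delta(\Lambda)$ (Pansu [Pa], Bourdon–Pajot [BP]).

For Theorem 1.1 we transplant this function to $N\backslash X$, solve an elliptic equation, and apply a Bochner identity. This scheme follows Li–Wang [LW] for $p=2$, and [PST], [CCW] for general $p$. In particular, [CCW, Theorem 1.1] already contains the constant $Qp/4$ of Proposition 4.2(i), for $p$-harmonic functions of finite $p$-energy with $p\ge1+\sqrt{Q+1}$. We reach the whole range by using $3$-harmonic functions for every $p$. In the complex case Ricci curvature alone does not suffice, and we combine three divergence identities.

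For Theorem 1.4 we use a length–area argument in the spirit of [Pa], [Bo]. The main point is a uniform integrability estimate at the critical exponent, which needs only a first moment of the cocycle. It makes a Busemann cocycle a coboundary, by a criterion of Moore–Schmidt and Aaronson–Weiss type ([MS], [AW]). Ergodicity then forces the boundary map to be Möbius, as in Sullivan's rigidity argument [Su1].

## 2. Discrete groups of isometries of CAT(−1) spaces

I. *Notation.* The letters $c,C$ denote positive constants which may change from line to line. The Gromov product $(y|y')_o$ extends continuously to $Y\cup\partial Y$. The function $\rho(y,y')=\rho_o(y,y')=e^{-(y|y')_o}$ satisfies the triangle inequality there [NS], and is a metric on $\partial Y$. Clearly

$$\rho(y,y')\le e^{d(y,y')-d(o,y)}.\tag{4}$$

Hence, if $e=\lambda_0,\dots,\lambda_l=\lambda'$ is a path in a Cayley graph of $\Lambda$,

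$$\rho(\lambda o,\lambda\lambda'o)\le C\sum_{i=0}^l e^{-d(o,\lambda\lambda_io)}.\tag{5}$$

For $\zeta\in\partial Y$ put

$$b_\zeta(y,y')=\lim_{z\to\zeta}\big(d(y,z)-d(y',z)\big)=2(y'|\zeta)_y-d(y,y')=d(y,y')-2(y|\zeta)_{y'}.\tag{6}$$

The limit set of $\Lambda$ is denoted by $\mathcal L$. We fix $x_0\in X$, with stabilizer $K<G$, and set $|g|=d(x_0,gx_0)$ and $U=\{g\mid |g|\le1\}$.

II. *Results to be quoted.*

(A) An embedding $\partial X\to\partial Y$ which preserves the cross-ratios of $\rho$ extends uniquely to an isometric embedding $X\to Y$ [Bo, Theorem 0.1].

(B) If $\mathcal L$ is infinite and $\delta=\delta(\Lambda)<\infty$, there are finite measures $m_y$, $y\in Y$, with support $\mathcal L$, such that $\lambda_*m_y=m_{\lambda y}$ and $dm_o/dm_y(\zeta)=e^{-\delta b_\zeta(o,y)}$. Also $\#\{\lambda\mid d(o,\lambda o)\le R\}\le Ce^{\delta R}$ [Ro, Chapter 1]. If $\mathcal L$ has exactly two points, this count grows linearly.

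(C) For a discrete torsion-free $N<\mathrm{Isom}(X)^0$, the bottom of the spectrum $\lambda_0(N\backslash X)$ equals $\delta(N)(Q-\delta(N))$ if $\delta(N)\ge Q/2$, and $Q^2/4$ otherwise ([Su2], [Co]).

(D) A nontrivial normal subgroup $N$ of a lattice satisfies $\delta(N)>Q/2$. This is due to Roblin and Jaerisch; see [MYJ, Theorem 1.4], noting that $N$ is nonelementary and that lattices are of divergence type.

(E) A torsion-free lattice $\Gamma$ has a fundamental domain $\mathcal F\subset X$ with the following property. If $l(x)$ is the largest word length of an element $\gamma$ for which $\gamma\mathcal F$ meets $B(x,1)$, then $l\in L^p(\mathcal F)$ for all $p<Q$. Indeed, $l=O(e^t)$ at height $t$ in a cusp, and the volume above that height is $O(e^{-Qt})$ [Sh, §3.IV and Appendix].

## 3. Principal bundles and cocycle rigidity

I. *Preliminaries.* Choose a one-parameter group $a_t$ translating a geodesic through $x_0$ at unit speed. Let $P$ be the stabilizer of $\xi_0=\lim_{t\to+\infty}a_{-t}x_0$, so that $a_tqa_{-t}$, $t\ge0$, is bounded for each $q\in P$. We have $P=ZN_0$, where $Z$ centralizes $a_1$, $Z/\langle a_1\rangle$ is compact, and $a_tqa_{-t}\to e$ for $q\in N_0$. Choose $\mathsf w\in K$ with $\mathsf wa_t\mathsf w^{-1}=a_{-t}$. Since $G=P\cup P\mathsf wP$, the subgroup $P$ is maximal. Finally, choose a nontrivial one-parameter group $n_s$ with $a_tn_sa_{-t}=n_{se^t}$. Then $n_1\notin P$.

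We prove Theorem 1.4 by assuming $\delta(\Lambda)\le Q$ and deriving all the conclusions. Functions invariant under $\Lambda$ are identified with functions on $M=\Lambda\backslash\tilde M$. Until the end of §3.V we assume that $G$ is ergodic on $M$. Then so is $a_1$, by Moore's theorem. From now on $t$ is an integer. Put

$$F(\omega)=\pi(\omega)o,\qquad D_t(\omega)=d(F(\omega),F(a_t\omega)).$$

For $g$ in a compact set, the functions $d(F(\omega),F(g\omega))$ are bounded in $L^1(M)$, and hence form a tight family. We use this repeatedly.

3.1 LEMMA. *Let $B\subset M$ have positive measure, with $\{g\mid gB\cap B\neq\emptyset\}$ bounded. Let $\omega\in B$ and $u\in U$ be independent and uniformly distributed, and let $0\le s\le1$, $t\ge1$. Then the density $f$ of $ua_tn_s\omega$ with respect to $\mu$ satisfies*

$$f\le Ce^{-Qt},\qquad\sum_{\lambda}f(\lambda m)\le C\quad(m\in M).\tag{7}$$

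*Proof.* We have $f(\omega')=\mu(B)^{-1}\,\mathbb P[(ua_tn_s)^{-1}\omega'\in B]$. The second bound follows, since $B$ meets each $\Lambda$-orbit at most once. If $u$ and $u_0$ both belong to this event, then $d(ua_tx_0,u_0a_tx_0)\le C$. The law of $ua_tx_0$ is $K$-invariant and is carried by points at distance at least $t-1$ from $x_0$. It therefore gives a ball of radius $C$ mass $O(e^{-Qt})$. □

In particular,

$$\mathbb P[d(o,F(ua_tn_s\omega))\le R]\le Ce^{-Qt}\,\#\{\lambda\mid d(o,\lambda o)\le R\}.\tag{8}$$

II. *The boundary map.* Convergence in measure is understood on sets of finite measure.

3.2 LEMMA. *The limit $\phi(\omega)=\lim_{t\to+\infty}F(a_t\omega)\in\mathcal L$ exists almost everywhere, and $F(g_ta_t\omega)\to\phi(\omega)$ in measure for every bounded sequence $g_t$. One has $\phi(g\omega)=\phi(\omega)$ almost everywhere if and only if $g\in P$. Moreover $\phi(\mathsf w\omega)\ne\phi(\omega)$ almost everywhere.*

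*Proof.* By Kingman's theorem, $D_t/t$ converges almost everywhere to a constant $\ell$. Taking $R=t/2$ in (8) shows that $\ell\ge1/2$. Put $y_t=F(a_t\omega)$. By Birkhoff's theorem $d(y_t,y_{t+1})=o(t)$, so (4) gives $\rho(y_t,y_{t+1})\le e^{-\ell t+o(t)}$. Thus $y_t$ converges to a point $\phi(\omega)\in\mathcal L$, with $\rho(y_t,\phi(\omega))\le e^{-\ell t+o(t)}$. By (6),

$$b_{\phi(\omega)}(y_0,y_t)=\ell t+o(t).\tag{9}$$

The assertion on $g_t$ follows from (4) and tightness. Applied to $g_t=a_tqa_{-t}$, it gives invariance under $P$.

If $\phi$ were invariant under some $g\notin P$, it would be invariant under $G$. Then $g\mapsto\int_M b_{\phi(\omega)}(F(\omega),F(g\omega))\,d\mu$ would be a homomorphism $G\to\mathbb R$, hence zero. But by (9) and Birkhoff's theorem its value at $a_1$ is $\ell$. Finally, the set $\{\phi(\mathsf w\omega)=\phi(\omega)\}$ is invariant under $\Lambda$ and $a_1$, and is not conull. So it is null. □

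III. *The main estimate.*

3.3 PROPOSITION. *We have $\delta(\Lambda)=Q$, and there are $c,C>0$ such that $\mu\{m\in M\mid |D_t(m)-t|\le C\}\ge c$ for all large $t$.*

*Proof.* By Lemma 3.2 and properness, we may choose $B$ as in Lemma 3.1 so that $\phi(n_1\omega)\ne\phi(\omega)$ on $B$. Let $k=\lceil e^t\rceil$, and let $U'\subset G$ be a ball containing $Un_sU$ for all $0\le s\le1$. Take independent uniform variables $\omega\in B$, $u,u''\in U$, $u'\in U'$ and $j\in\{0,\dots,k-1\}$. Put

$$\omega_t=ua_tn_{j/k}\,\omega,\qquad\Theta_t=e^t\rho(F(\omega_t),F(u'\omega_t)).$$

The density $f_t$ of $\omega_t$ satisfies (7).

*Step 1: $\liminf\mathbb E\,\Theta_t>0$.* Let $\bar\rho(\omega_1,\omega_2)$ be the average of $\rho(F(u\omega_1),F(u''\omega_2))$ over $u,u''$. It satisfies the triangle inequality. Since $a_tn_{(j+1)/k}=n_{e^t/k}\,a_tn_{j/k}$,

$$\mathbb E\,\bar\rho(a_t\omega,a_tn_1\omega)\le k\,\mathbb E\,\rho\big(F(\omega_t),F(u''n_{e^t/k}u^{-1}\omega_t)\big)\le C\,\mathbb E\,\Theta_t.$$

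The last inequality holds because, for fixed $u$, the law of $u''n_{e^t/k}u^{-1}$ is at most $C$ times that of $u'$. By Lemma 3.2, the left side tends to $\mathbb E\,\rho(\phi(\omega),\phi(n_1\omega))>0$.

*Step 2: the variables $\Theta_t$ are uniformly integrable.* By Lemma 3.2, $\mathcal L$ has at least two points. So (B) gives $\#\{\lambda\mid d(o,\lambda o)\le R\}\le Ce^{QR}$. As $Q>1$, it follows that

$$\sum_{\lambda\in A}e^{-d(o,\lambda o)}\le C|A|^{1-1/Q}$$

for each finite $A\subset\Lambda$. Let $f$ be a summable function on $\Lambda$ with $0\le f\le Ce^{-Qt}$. Integrating over its level sets and using Hölder's inequality, we get

$$\sum_\lambda f(\lambda)e^{-d(o,\lambda o)}\le C\int_0^{Ce^{-Qt}}\#\{f>s\}^{1-1/Q}\,ds\le Ce^{-t}\Big(\sum_\lambda f(\lambda)\Big)^{1-1/Q}.$$

The same bound holds for right translates of $f$. Hence (5) gives, for $m\in M$,

$$e^t\sum_\lambda f(\lambda)\,\rho(F(\lambda m),F(u'\lambda m))\le C\,(1+L(u',m))\Big(\sum_\lambda f(\lambda)\Big)^{1-1/Q}.$$

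Regard $\Theta_t$ as a function of $(u',\omega_t)$. Apply the last bound to $f(\lambda)=f_t(\lambda m)\,1[\Theta_t(u',\lambda m)>T]$, and denote the sum of this function by $h(u',m)$. Then

$$\mathbb E[\Theta_t;\ \Theta_t>T]\le C\iint(1+L)\,h^{1-1/Q}\,du'\,d\mu,\qquad h\le C,\qquad\iint h=\mathbb P[\Theta_t>T].$$

Taking $T=0$ bounds $\mathbb E\,\Theta_t$, so $\iint h\le C/T$. Since $L$ is integrable on $U'\times M$, the expectation on the left tends to $0$ as $T\to\infty$, uniformly in $t$.

*Step 3.* By Steps 1 and 2, $\mathbb P[\Theta_t\ge c]\ge c$ for large $t$. By (4) and the tightness of $d(F(\omega_t),F(u'\omega_t))$, we obtain

$$\mathbb P[d(o,F(\omega_t))\le t+C]\ge c.$$

In view of (8), this excludes $\delta(\Lambda)<Q$. Also by (8), $\mathbb P[d(o,F(\omega_t))\le t-R]\le Ce^{-QR}$. So $|d(o,F(\omega_t))-t|\le C$ with probability at least $c$.

Put $\omega'=n_{j/k}\omega$. The variables $d(o,F(\omega'))$ and $d(F(\omega_t),F(a_t\omega'))$ are tight, and the projection of $\omega'$ to $M$ has bounded density. The proposition follows. □

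IV. *The boundary map is Möbius.* Let $\mathsf b(x)=b_{\xi_0}(x,x_0)$ on $X$, and let $\chi(q)=\mathsf b(qx_0)$. This is a character of $P$, with $\chi(a_t)=t$. Define a real cocycle of $P$ over $M$ by

$$\sigma(q,\omega)=b_{\phi(\omega)}(F(\omega),F(q\omega))-\chi(q).$$

3.4 LEMMA. *There is a measurable $\psi:M\to\mathbb R$ such that, for each $q\in P$, $\sigma(q,m)=\psi(qm)-\psi(m)$ almost everywhere.*

*Proof.* With $y_t=F(a_t\omega)$, formula (6) gives

$$\sigma(a_t,\omega)=D_t-t-2(y_0|\phi(\omega))_{y_t}.$$

The last Gromov product has the same law as $(y_{-t}|\phi(\omega))_{y_0}$. This is tight, because $y_{-t}=F(\mathsf w^{-1}a_t\mathsf w\omega)$ converges in measure to $\phi(\mathsf w\omega)\neq\phi(\omega)$. So Proposition 3.3 gives $\mu\{|\sigma(a_t,\cdot)|\le C\}\ge c$ for large $t$.

Consider the unitary representation of $P$ on $L^2(M\times\mathbb R)$ defined by $q(m,s)=(qm,s+\sigma(q,m))$. It is measurable, hence continuous. The indicator $f$ of $M\times[-C,C]$ satisfies $\langle a_tf,f\rangle\ge c$ for large $t$. By the mean ergodic theorem there is a nonzero $a_1$-invariant vector $f^*\ge0$. Averaging over $Z/\langle a_1\rangle$, we make it $Z$-invariant. By Mautner's lemma it is then $P$-invariant.

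By ergodicity, the measure $f^*(m,s)^2\,ds$ has finite nonzero mass for almost every $m$. Let $\psi(m)$ be its smallest median. □

Define Busemann functions on $Y$ by $h_\omega(y)=b_{\phi(\omega)}(y,F(\omega))-\psi(\omega)$. They satisfy

$$h_{q\omega}=h_\omega+\chi(q),\qquad h_{\lambda\omega}=h_\omega\circ\lambda^{-1}.$$

For Busemann functions $h,h'$ with distinct centers $\zeta,\zeta'$, put

$$[h,h']=\min(h+h')=h(o)+h'(o)+2\log\rho(\zeta,\zeta').$$

The function $[h_\omega,h_{\mathsf w\omega}]$ is invariant under $\Lambda$ and $a_1$, so it is constant. Adding a constant to $\psi$, we make it zero. On $X$, the functions $\mathsf b_g=\mathsf b\circ g$, centered at $g^{-1}\xi_0$, likewise satisfy $\mathsf b_{qg}=\mathsf b_g+\chi(q)$ and $[\mathsf b_g,\mathsf b_{\mathsf wg}]=0$.

If $g'g^{-1}\notin P$, write $g=qg''$ and $g'=q'\mathsf wg''$ with $q,q'\in P$. Then, for almost every $\omega$,

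$$[h_{g\omega},h_{g'\omega}]=\chi(q)+\chi(q')=[\mathsf b_g,\mathsf b_{g'}].$$

We now apply Fubini's theorem. For almost every $\omega$, the formula $\phi_\omega(g^{-1}\xi_0)=\phi(g\omega)$ defines a measurable map $\partial X\to\mathcal L$, and there is a measurable function $k>0$ such that

$$\rho(\phi_\omega\xi,\phi_\omega\xi')=k(\xi)k(\xi')\rho(\xi,\xi')\quad\text{for almost all }(\xi,\xi').$$

Fix two generic points $\xi_1,\xi_2$. Then

$$k(\xi)=\frac{\rho(\phi_\omega\xi,\phi_\omega\xi_1)+\rho(\phi_\omega\xi,\phi_\omega\xi_2)}{k(\xi_1)\rho(\xi,\xi_1)+k(\xi_2)\rho(\xi,\xi_2)}$$

is essentially bounded above and away from zero. So $\phi_\omega$ agrees almost everywhere with a bi-Lipschitz embedding, which preserves cross-ratios by continuity. By (A) it extends to an isometric embedding $\Psi_\omega:X\to Y$. Uniqueness in (A) gives the two equivariance properties.

V. *The image is a lattice: End of the proof of Theorem* 1.4. Call an isometric copy of $X$ in $Y$ a *plane* if its boundary lies in $\mathcal L$. Almost every $W_\omega=\Psi_\omega(X)$ is a plane. We claim that some plane has boundary equal to $\mathcal L$.

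Choose $C_0$ so that $E=\{m\mid d(\Psi_mx_0,F(m))\le C_0\}$ has positive measure. The average of $1_E(gm)$ over the shell $t\le|g|<t+1$ has integral $\mu(E)$ over $M$. By Fatou's lemma its limit superior is positive on a set of positive measure. Fix a generic $\omega$ in this set. Then $\int_G1_E(g\omega)e^{-Q|g|}\,dg=\infty$. If $g\omega$ projects to $E$, the point $\Psi_\omega(g^{-1}x_0)$ lies within $C_0$ of $\pi(g\omega)o$. Consequently

$$\sum_{\lambda\in A}e^{-Qd(o,\lambda o)}=\infty,\qquad\text{where }A=\{\lambda\mid d(\lambda o,W_\omega)\le C_0\}.\tag{10}$$

Suppose that the claim fails. The planes within distance $C_0$ of $o$ form a compact family. So there is $\varepsilon>0$ such that the boundary of each of them misses a $2\varepsilon$-ball centered in $\mathcal L$. For $\lambda\in A$, put

$$O_\lambda=\{\zeta\in\mathcal L\mid\rho_{\lambda o}(\zeta,\partial W_\omega)\ge\varepsilon\}.$$

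Applying the previous remark to $\lambda^{-1}W_\omega$, we get from (B) that $m_{\lambda o}(O_\lambda)\ge c$. Hence $m_o(O_\lambda)\ge ce^{-Qd(o,\lambda o)}$.

These sets have bounded overlap. Indeed, let $\zeta\in O_\lambda\cap O_{\lambda'}$, and put $y=\lambda o$, $y'=\lambda'o$, $d=d(y,y')$. Since $(\zeta|y')_y+(\zeta|y)_{y'}=d$, we may assume that $(\zeta|y')_y\ge d/2$. Extending a geodesic in $W_\omega$ gives $\xi\in\partial W_\omega$ with $(y'|\xi)_y\ge d-C$. Then $\varepsilon\le\rho_y(\zeta,\xi)\le e^{-d/2}+e^{C-d}$, which bounds $d$. Bounded overlap contradicts (10), and the claim follows.

Let $W$ be a plane with $\partial W=\mathcal L$. It is the union of the geodesics joining points of $\mathcal L$. Thus it is $\Lambda$-invariant, and it contains, hence equals, almost every $W_\omega$. The map $\omega\mapsto\Lambda\Psi_\omega$ pushes $\mu|_M$ to a $G$-invariant probability measure on $\Lambda\backslash\mathrm{Isom}(X,W)$. So $\Lambda$ acts on $W$ as a lattice, and the kernel is finite by discreteness.

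It remains to remove ergodicity. By subadditivity in $g$, integrability is equivalent to $L\in L^1(U\times M)$. Hence almost every ergodic component is again integrable and proper. The plane $W$ depends only on $\Lambda$, and $\Psi$ is determined by the limit $\phi$, whose definition does not involve the measure. The general case follows. □

VI. *Proof of Corollary* 1.5. (i) Let $\varphi:\Gamma\to\Lambda$ be the isomorphism, and assume first that $\Gamma$ is torsion free. Take $\tilde M=G=\mathrm{Isom}(X)^0$, with $\varphi(\gamma)\cdot g=g\gamma^{-1}$. This bundle is proper, and it is integrable by (E). In case of equality, $\Psi_g=\Psi\circ g^{-1}$ almost everywhere for a single embedding $\Psi$, which is then equivariant.

In general, pass to a torsion-free normal subgroup of finite index. An embedding equivariant for this subgroup is unique, since it must match attracting fixed points. Hence it is $\Gamma$-equivariant.

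(ii) By Gromov's theorem, as used in [Sh, Corollary 1.3], almost every point of the universal cover has a proper orbit map for $G=\mathrm{Spin}(n,1)$. The sets $\{x\in S\mid gx\notin S\text{ for }|g|>R\}$, with $S$ in a compact exhaustion and $R\in\mathbb N$, show that the universal cover is a proper bundle. It is integrable because the base is compact. Apply Theorem 1.4. For the last assertion, note that $\delta(\Lambda)\le Q$ when $Y=X$.

(iii) Let $\Lambda<G=\mathrm{Isom}(X)^0$ be a uniform lattice. Inducing an integrable $(\Lambda,\Lambda)$-coupling to $G$ on one side gives an integrable proper $\Lambda$-bundle. Theorem 1.4, with $Y=X$, then yields a $\Lambda\times\Lambda$-equivariant measurable map from the coupling to $\mathrm{Isom}(X)$. The remaining steps are general results of [BFS, §2 and Appendix A]: such a map is unique, its existence for all integrable couplings is equivalent to $1$-tautness of $\mathrm{Isom}(X)$, and $1$-tautness implies the stated classification. □

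## 4. Harmonic functions and the bottom of the spectrum

I. *Existence.* Let $N<G=\mathrm{Isom}(X)^0$ be discrete and torsion free, and let $V=N\backslash X$. Functions on $V$ are also viewed as functions on $N\backslash G$.

A function $v$ is *$r$-harmonic* if $\mathrm{div}(|dv|^{r-2}\nabla v)=0$ weakly. We need only $r=2,3$. Such functions satisfy interior $C^{1,\alpha}$ estimates, and are smooth where $dv\neq0$. On $X$ they obey

$$|dv(x)|\le C\|v-c_0\|_{L^p(B(x,1))}\qquad(p>2,\ c_0\in\mathbb R).\tag{11}$$

These facts follow from [To], [Tr] and the homogeneity of the equation.

4.1 PROPOSITION. *Assume that $\lambda_0(V)>0$, and let $p>2$ and $r\in\{2,3\}$. Let $u$ be a bounded measurable function on $V$ such that $\|u(\cdot\,g)-u\|_{L^p(N\backslash G)}$ is locally bounded in $g$, while $u-c_0\notin L^p(V)$ for every constant $c_0$. Then $V$ carries a nonconstant $r$-harmonic function $v$ with $|dv|\in L^p(V)$.*

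*Proof.* By subadditivity, $\|u(\cdot\,g)-u\|_p\le C(1+|g|)$. Let $k(g)$ be the probability density proportional to $e^{-(Q+1)|g|}$, and define

$$u_0(x)=\int k(g)u(xg)\,dg,\qquad\theta(x)=(Q+1)\iint k(g)k(g')\,|u(xg)-u(xg')|\,dg\,dg'.$$

Differentiating the kernel shows that $|du_0|\le\theta$ and $|d\theta|\le C\theta$. Also $\theta>0$. By Minkowski's inequality, $\theta$ and $u_0-u$ lie in $L^p(V)$.

On a smooth bounded domain $\Omega\subset V$, let $v$ be the $r$-harmonic function with boundary values $u_0$. Then $|v|\le\sup|u|$. Put $z=v-u_0$ and $m=|z|+\theta$. We have

$$d(zm^{p-r})=m^{p-r}(\tau\,dv+O(\theta)),\qquad\tau=1+(p-r)\frac{|z|}m\ge\min\{1,p-2\}.$$

Testing the equation against $zm^{p-r}$ and using Hölder's inequality, we get

$$\int_\Omega m^{p-r}|dv|^r\le C\int_\Omega m^{p-r}\theta^r.$$

Since $\lambda_0(V)>0$ and $r\ge2$, the inequality $\|f\|_r\le C\|df\|_r$ holds on $W^{1,r}_0(\Omega)$, with $C$ independent of $\Omega$. Apply it to $f=zm^{(p-r)/r}$, whose gradient is at most $Cm^{(p-r)/r}(|dv|+\theta)$. This gives

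$$\int_\Omega m^p\le C\int_\Omega m^{p-r}\theta^r.$$

Hence $\|z\|_p\le C\|\theta\|_p$. For $p>r$ this follows from Hölder's inequality, and for $p\le r$ from $m\ge\theta$.

Let $\Omega$ exhaust $V$. A subsequence converges in $C^1_{\rm loc}$ to an $r$-harmonic function $v$ with $v-u\in L^p(V)$. In particular $v$ is not constant. Taking $c_0=u(x)$ in (11) and integrating over $V$ shows that $|dv|\in L^p(V)$. □

II. *The Bochner inequalities.*

4.2 PROPOSITION. *Let $p>2$, let $v$ be a nonconstant function on $V$ with $|dv|\in L^p(V)$, and put $f=|dv|^{p/2}$. In each of the following cases, $f\in W^{1,2}(V)$ and the stated inequality holds.*

(i) *If $X$ is real hyperbolic, $v$ is $3$-harmonic and $p\ge4-4/Q$, then $\int|df|^2\le\frac{Qp}4\int f^2$.*

(ii) *If $X$ is complex hyperbolic and $v$ is harmonic, then $\int|df|^2\le\frac p4\big(4+t(Q-2)\big)\int f^2$, where $t=\max\{p-4,0\}/(p-2)$.*

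*Proof.* Let $r=3$ in case (i) and $r=2$ in case (ii). We work on the open set where $w=|dv|>0$. Put $\nu=\nabla v/w$ and $H=\nabla^2v/w$. Write

$$\nabla\log w=H\nu=\alpha\nu+\kappa,\qquad\kappa\perp\nu,$$

and let $A$ be the compression of $H$ to $\nu^\perp$. Then $\nabla_\xi\nu$ is the projection of $H\xi$ to $\nu^\perp$. The equation for $v$ says that $\mathrm{tr}A=\mathrm{div}\,\nu=-(r-1)\alpha$.

Every vector field $\xi$ satisfies

$$\mathrm{div}\big(\nabla_\xi\xi-(\mathrm{div}\,\xi)\xi\big)=\mathrm{Ric}(\xi,\xi)+\mathrm{tr}\big((\nabla\xi)^2\big)-(\mathrm{div}\,\xi)^2.\tag{12}$$

Let $Z_1=\nabla_\nu\nu-(\mathrm{div}\,\nu)\nu=\kappa+(r-1)\alpha\nu$. For this and later fields $Z_i$, write $E_i=w^{-p}\,\mathrm{div}(w^pZ_i)$. By (12),

$$E_1=p|\kappa|^2+(r-1)(p-r+1)\alpha^2+|A|^2+\mathrm{Ric}(\nu,\nu)\ \ge\ c|H|^2-C.\tag{13}$$

*Integration by parts.* Let $\Phi=\max\{w-\varepsilon,0\}^p$. We have $\langle Z_1,\nabla w\rangle\ge0$ and $w\Phi'\ge p\Phi$, so $\mathrm{div}(\Phi Z_1)\ge\Phi E_1$. Multiply by $\eta^2$, where $\eta$ is a compactly supported cutoff, and integrate. Since $|Z_1|\le C|H|$, (13) gives

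$$\int\eta^2\Phi|H|^2\le C\int(\eta^2+|d\eta|^2)w^p.$$

Hence $\int w^p|H|^2<\infty$. Approximating $f$ by $\max\{f-\varepsilon,0\}$, we see that $f\in W^{1,2}(V)$ and

$$\int|df|^2=\frac{p^2}4\int w^p|H\nu|^2.$$

Now let $Z$ be any smooth field on $\{w>0\}$ with $|Z|\le C|H|$ and $|\mathrm{div}Z|\le C(1+|H|^2)$. Then $\int\mathrm{div}(w^pZ)=0$. Indeed, cutting off between $w=\varepsilon$ and $w=2\varepsilon$ creates an error $O(\int_{w\le2\varepsilon}w^p|H|^2)$, and cutting off at infinity creates an error $O(\int|d\eta|\,w^p|H|)$. Both tend to zero.

*Case* (i). Here $\mathrm{Ric}(\nu,\nu)=-Q$ and $|A|^2\ge4\alpha^2/Q$. So

$$E_1\ge p|\kappa|^2+(2p-4+4/Q)\alpha^2-Q\ge p|H\nu|^2-Q.$$

Integrating against $w^p$ proves (i).

*Case* (ii). Here $\mathrm{Ric}=-(Q+2)$, and the holomorphic sectional curvature is $-4$. Let $\mathcal D=\{\nu,J\nu\}^\perp$, and write

$$H\nu=\alpha\nu+\gamma J\nu+x,\qquad HJ\nu=\gamma\nu+\beta J\nu-Jy\qquad(x,y\in\mathcal D).$$

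Let $S$ be the compression of $H$ to $\mathcal D$, and let $T=\mathrm{tr}S$. For $e\in\mathcal D$,

$$\nabla_\nu\nu=\gamma J\nu+x,\qquad\nabla_{J\nu}\nu=\beta J\nu-Jy,\qquad\nabla_e\nu=Se-\langle e,Jy\rangle J\nu.$$

Since $J$ is parallel, $\mathrm{div}\,\nu=\beta+T$ and $\mathrm{div}\,J\nu=-\gamma$. We use two further fields:

$$Z_2=\nabla_{J\nu}J\nu-(\mathrm{div}\,J\nu)J\nu=y+\gamma J\nu-\beta\nu,\qquad Z_3=\gamma J\nu-\beta\nu.$$

Formula (12), with $\xi=J\nu$, gives

$$\mathrm{div}Z_2=-(Q+2)+2\langle x,y\rangle+\mathrm{tr}(JSJS).$$

For $Z_3$, consider the one-form $\vartheta=\langle\nabla\nu,J\nu\rangle$. It has $\vartheta(\nu)=\gamma$, $\vartheta(J\nu)=\beta$ and $\vartheta(e)=-\langle e,Jy\rangle$. With $R(\xi,\xi')=[\nabla_\xi,\nabla_{\xi'}]-\nabla_{[\xi,\xi']}$,

$$d\vartheta(\nu,J\nu)=\langle R(\nu,J\nu)\nu,J\nu\rangle+2\langle\nabla_{J\nu}\nu,J\nabla_\nu\nu\rangle=4-2\langle x,y\rangle.$$

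Also $[\nu,J\nu]=-\gamma\nu-\beta J\nu+Jx+Jy$, so

$$\vartheta([\nu,J\nu])=-\gamma^2-\beta^2-\langle x,y\rangle-|y|^2.$$

The sum of these two quantities is $\nu(\beta)-(J\nu)(\gamma)$. Therefore

$$\mathrm{div}Z_3=(J\nu)(\gamma)-\nu(\beta)-\gamma^2-\beta(\beta+T)=-4+3\langle x,y\rangle+|y|^2-\beta T.$$

Adding the terms $p\langle Z_i,H\nu\rangle$, we arrive at

$$\begin{aligned}
E_1&=p(\gamma^2-\alpha\beta)+p|x|^2+2|y|^2+|S|^2-T^2-2\beta T-p\alpha T-(Q+2),\\
E_2&=p(\gamma^2-\alpha\beta)+(p+2)\langle x,y\rangle+\mathrm{tr}(JSJS)-(Q+2),\\
E_3&=p(\gamma^2-\alpha\beta)+3\langle x,y\rangle+|y|^2-\beta T-4.
\end{aligned}$$

Choose

$$a=\frac{p+1-t}{p-2}>1,\qquad b=a-t>0,\qquad\sigma=1+a+b=p(a-1),\qquad\tau=3a+b(p-1)-3>0.$$

Harmonicity gives $\beta=-\alpha-T$. After this substitution the coefficient of $\alpha T$ in $E=aE_1-bE_2+(1-t)E_3$ is $p-ap+\sigma=0$, and

$$\begin{aligned}
E={}&p(\alpha^2+\gamma^2+|x|^2)+(1+b)T^2+\big[a|S|^2-b\,\mathrm{tr}(JSJS)\big]\\
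&+\big[\sigma(|x|^2+|y|^2)-\tau\langle x,y\rangle\big]-4-t(Q-2).
\end{aligned}$$

The first bracket is nonnegative, because $\mathrm{tr}(JSJS)\le|S|^2$ and $a\ge b$. So is the second, because

$$2\sigma-\tau=4-p+t(p-2)=\max\{4-p,0\}.$$

Thus $E\ge p|H\nu|^2-4-t(Q-2)$. Since $\int w^pE=0$, this proves (ii). □

## 5. Proofs of Theorems 1.1 and 1.2

I. *Proof of Theorem* 1.1. Passing to a subgroup of finite index changes none of the exponents, so we may assume that $\Gamma$ is torsion free. By Corollary 1.5(i), $N$ is nontrivial, and then $\delta(N)>Q/2$ by (D). This settles the case $Q=2$. Assume $Q\ge3$, and put $V=N\backslash X$. By (C),

$$\lambda_0(V)=\delta(N)(Q-\delta(N)).$$

There is nothing to prove if $\lambda_0(V)=0$, so assume $\lambda_0(V)>0$.

Then $\Lambda$ is not amenable, for otherwise $L^2(N\backslash G)=\mathrm{Ind}_\Gamma^G\ell^2(\Lambda)$ would have almost invariant vectors. It follows that $\mathcal L$ has at least two points. Indeed, if $\mathcal L=\{\zeta\}$, then $\Lambda$ preserves the horospheres at $\zeta$, so $d(\lambda y,y)\to0$ as $y\to\zeta$ along a ray. The probability measures on $\Lambda$ proportional to $e^{-Qd(\lambda o,y)}$ would then be asymptotically invariant.

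Fix $\zeta\in\mathcal L$, and put $u_\Lambda(\lambda)=\rho(\lambda o,\zeta)$. This function has at least two limit values at infinity, so $u_\Lambda-c_0\notin\ell^p(\Lambda)$ for every $c_0$. Let $\max\{\delta(\Lambda),2\}<p<Q$. By (5),

$$\|u_\Lambda(\cdot\,\lambda')-u_\Lambda\|_{\ell^p}\le C|\lambda'|,$$

where $|\lambda'|$ is the word length. Define $u$ on $V$ by $u=u_\Lambda(\varphi(\gamma))$ on $\gamma\mathcal F$. By (E), $u$ satisfies the hypotheses of Proposition 4.1. So Proposition 4.2 provides a nonzero test function $f$ for $\lambda_0(V)$.

This function cannot attain $\lambda_0(V)$. A nonnegative minimizer is unique up to scale, so it would be invariant under the infinite deck group $\Lambda$, and could not be square integrable (compare [Sh, Lemma 5.5]).

In the real case we conclude that $\lambda_0(V)<Qp/4$ whenever $\delta(\Lambda)<p<Q$ and $p\ge4-4/Q$. Note that $2<4-4/Q<Q$. If $\delta(\Lambda)<4-4/Q$, take $p=4-4/Q$. This gives $\lambda_0(V)<Q-1$, that is, $\delta(N)>Q-1$. Otherwise let $p$ decrease to $\delta(\Lambda)$. This gives

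$$4\,\delta(N)(Q-\delta(N))\le Q\,\delta(\Lambda),$$

which implies (2).

In the complex case, letting $p$ decrease to $\max\{\delta(\Lambda),2\}$ gives (3). For $p\le Q$ we have $t\le(Q-4)/(Q-2)$, so the right side of (3) is at most $Qp/4$. The other assertions follow as in the real case. □

II. *Proof of Theorem* 1.2. Suppose that $N$ is trivial. By Corollary 1.5(i), $\delta(\Lambda)\ge Q\ge2$, so the right side of (1) is $(Q+\delta(\Lambda))/2\ge Q$. Equality means $\delta(\Lambda)=Q$, and the same corollary supplies the embedding. Conversely, an equivariant isometric embedding forces $N=\{e\}$ and $\delta(\Lambda)=Q$.

Suppose that $N$ is nontrivial. We show that (1) is strict. If $\delta(\Lambda)\ge Q$, this follows from (D). If $2<\delta(\Lambda)<Q$, both terms of the minimum in (2) exceed $Q-\delta(\Lambda)/2$. In the remaining case $\delta(\Lambda)\le2$ and $\delta(\Lambda)<Q$. Then $\delta(\Lambda)<4-4/Q$, and Theorem 1.1 gives $\delta(N)>Q-1$. □

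## 6. Reflection groups: Proof of Theorem 1.3

I. *The construction.* Realize $X$ by the bilinear form $\langle\cdot,\cdot\rangle$ associated with $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$. For a large rational prime $q$, let $\Delta_q$ be the principal congruence subgroup of level $q$, over $\mathbb Z[\sqrt2]$, in the identity component of the orthogonal group. The manifolds $M_q=\Delta_q\backslash X$ are closed and have volume at most $q^C$. Their first positive eigenvalues are bounded below uniformly [BS]. All constants below are independent of $q$.

Let $\mathcal H$ be the union of the $\Delta_q$-translates of the hyperplane $e_1^\perp$. For $\gamma\in\Delta_q$, the number $\langle\gamma e_1,e_1\rangle-1$ lies in $q\mathbb Z[\sqrt2]$. Its Galois conjugate has modulus at most $2$, since the conjugate form is definite. Thus either $\gamma e_1=e_1$, or $|\langle\gamma e_1,e_1\rangle|\ge q^2/2-1$. So distinct hyperplanes of $\mathcal H$ are at distance at least $R=\log q$.

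Let $\Pi$ be the closure of a component of $X\setminus\mathcal H$. Its stabilizer $\Lambda<\Delta_q$ acts on it cocompactly. The reflections in the walls of $\Pi$ generate a group $N'$ with fundamental domain $\Pi$, normalized by $\Lambda$. Let $N$ be its orientation-preserving subgroup. Then $\Gamma=N\rtimes\Lambda$ is a uniform lattice, and we take for $\varphi$ the projection onto $\Lambda$.

Let $\eta$ be the proportion of the volume of $M_q$ lying within distance $1$ of $\mathcal H$. The separation of the hyperplanes implies $\eta\to0$. We shall prove

$$Q-\delta(\Lambda)\ge c\eta,\qquad\delta(N)\le\frac Q2+C\sqrt\eta.\tag{14}$$

These give the inequality of Theorem 1.3. They also give $\delta(N)\to Q/2<Q-1$, so $\delta(\Lambda)\to Q$ by (2).

II. *The exponent of the image.* Let $f\in C_c^\infty(\Lambda\backslash X)$, and let $r$ be the signed distance from $\partial\Pi$, positive outside $\Pi$. On $\{r\ge-2\}$ the volume density is $\cosh^Qr$, which is comparable to $e^{Qr}$. Hardy's inequality in the variable $r$ gives

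$$\int_{r\ge-2}f^2\le C\int|df|^2.$$

Cut $f$ off between $r=-2$ and $r=-1$, and extend by zero. This gives a function $f_1$ on $M_q$, with $\|df_1\|_2\le C\|df\|_2$, which vanishes on a proportion $\eta$ of the volume. If $\bar f_1$ is its mean, the Cauchy–Schwarz inequality and the spectral gap give

$$\eta\|f_1\|_2^2\le\|f_1-\bar f_1\|_2^2\le C\|df\|_2^2.$$

Hence $\lambda_0(\Lambda\backslash X)\ge c\eta$, and the first part of (14) follows from (C).

III. *The exponent of the kernel.* Let $\mathcal Z$ be a maximal $1$-separated subset of $\mathcal H$. We claim that each ball of radius $k$ contains at most $Ce^{Qk}\theta_k$ points of $\mathcal Z$, where

$$\theta_k=\min\{e^{-k}+q^{-1/3},\ \eta+q^Ce^{-ck}\}.\tag{15}$$

A ball of radius $j\le R/3+1$ meets at most one hyperplane, and so contains $O(e^{(Q-1)j})$ points. A ball of radius $k>R/3$ is covered by $O(e^{Q(k-R/3)})$ balls of radius $R/3+1$. This proves the first bound.

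For the second, let $\mathcal A$ be the operator of averaging over balls of radius $k+2$. By the spectral gap, it has norm at most $Ce^{-ck}$ on $L^2_0(M_q)$. Let $h$ be the indicator of the unit neighborhood of $\mathcal H$. Then $\#(\mathcal Z\cap B(x,k))\le Ce^{Qk}\mathcal Ah(x')$ for every $x'\in B(x,1)$. Averaging over $x'$, and using $\|\mathcal Ah-\eta\|_2\le q^Ce^{-ck}$, proves the claim.

Let $L\ge1$ be a large constant. Put $\varepsilon=L\sqrt\eta$, $s=Q/2+\varepsilon$ and $s_k=e^{-\varepsilon k}\sqrt{\theta_k}$. Use the first bound in (15) for $k\le C_1\log q$ and the second beyond it, where $C_1$ is large. As $q\to\infty$, we obtain

$$\sum_{k\ge0}s_k\le C,\qquad\sum_{k\ge R/3}s_k\le\frac CL+o(1).\tag{16}$$

Consider on $\ell^2(\mathcal Z)$ the matrix $\mathcal K(z,z')=e^{-sd(z,z')}\,1[d(z,z')\ge R]$. We bound its norm by the method of Haagerup's inequality for free groups. Fix $\xi\in\partial X$ and a net $\mathcal N\subset X$. For $x\in\mathcal N$ and $z\in\mathcal Z$, let $T_k(x,z)=1$ if $x$ is within $C$ of the point at distance $k$ from $z$ on the ray $[z,\xi)$, and let $T_k(x,z)=0$ otherwise. The column sums of $T_k$ are bounded, and its row sums are $O(e^{Qk}\theta_k)$. So $\|T_k\|\le Ce^{Qk/2}\sqrt{\theta_k}$.

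Since the triangle $(z,z',\xi)$ is thin, we have, entry by entry,

$$\mathcal K\le C\sum_{k+l\ge R-C}e^{-s(k+l)}\,T_k^*T_l.$$

In each term $\max\{k,l\}\ge R/3$. By (16), $\|\mathcal K\|\le C/L+o(1)$. Fix $L$ so that $e^{2s}\|\mathcal K\|<1$ for all large $q$.

Finally, take $x_0$ in the interior of $\Pi$. For $e\ne g\in N'$, fold the segment $[x_0,gx_0]$ into $\Pi$. This gives a billiard path from $x_0$ to itself, whose sequence of walls determines $g$, and in which consecutive walls are distinct. Replace each of its $j$ reflection points by a point of $\mathcal Z$ within distance $1$. The new point lies on the same wall, and the length changes by at most $2j$.

The vector $v(z)=e^{-sd(x_0,z)}$ lies in $\ell^2(\mathcal Z)$, because $2s>Q$. Therefore

$$\sum_{e\neq g\in N'}e^{-sd(x_0,gx_0)}\le\sum_{j\ge1}e^{2sj}\langle\mathcal K^{j-1}v,v\rangle<\infty.$$

Thus $\delta(N)\le s$, which completes the proof of (14) and of Theorem 1.3. □

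## 7. Further remarks and related questions

7.1. We have not determined the exact set of pairs $(\delta(\Lambda),\delta(N))$ which occur for lattices. In particular, the constant in Theorem 1.3 need not match the constant $\sqrt Q/2$ in (2).

Ricci curvature alone cannot give a better constant. Let $4\le k\le Q$ be an integer, and let $V$ be the product of a flat torus of dimension $Q-k$ with the $(k+1)$-dimensional hyperbolic space of curvature $-Q/k$. Then $\dim V=Q+1$ and $\mathrm{Ric}\ge-Q$. A uniform lattice $\Lambda<\mathrm{SO}(k+1,1)$ acts cocompactly on $V$, and $\lambda_0(V)=Qk/4=Q\,\delta(\Lambda)/4$. This is equality in the spectral bound from which (2) was derived.

7.2. Corollary 1.5(ii) holds also for $\mathrm{SU}(n,1)$, with the fundamental group replaced by its image under an isogeny in the sense of [Sh, Theorem 7.1]. The proof given there produces a proper bundle with compact base, to which Theorem 1.4 applies.

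7.3. Can integrability be dropped from Theorem 1.4? Our proof needs it both to construct the boundary map and in Step 2 of Proposition 3.3. A positive answer would give measure equivalence rigidity for all the lattices considered here.

## References

[AW] J. Aaronson and B. Weiss, Remarks on the tightness of cocycles, *Colloq. Math.* 84/85 (2000).

[BFS] U. Bader, A. Furman and R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, *Invent. Math.* 194 (2013); arXiv:1006.5193.

[BCG] G. Besson, G. Courtois and S. Gallot, Lemme de Schwarz réel et applications géométriques, *Acta Math.* 183 (1999).

[Bo] M. Bourdon, Sur le birapport au bord des CAT(−1)-espaces, *Publ. Math. IHÉS* 83 (1996).

[BP] M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, *J. reine angew. Math.* 558 (2003).

[BS] M. Burger and P. Sarnak, Ramanujan duals II, *Invent. Math.* 106 (1991).

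[CCW] S.-C. Chang, J.-T. Chen and S. W. Wei, Liouville properties for $p$-harmonic maps with finite $q$-energy, *Trans. Amer. Math. Soc.* 368 (2016); arXiv:1211.2899.

[Co] K. Corlette, Hausdorff dimensions of limit sets I, *Invent. Math.* 102 (1990).

[DK] G. C. David and K. Kinneberg, Rigidity for convex-cocompact actions on rank-one symmetric spaces, arXiv:1609.02975.

[LW] P. Li and J. Wang, Complete manifolds with positive spectrum, *J. Differential Geom.* 58 (2001).

[MYJ] K. Matsuzaki, Y. Yabuki and J. Jaerisch, Normalizer, divergence type, and Patterson measure for discrete groups of the Gromov hyperbolic space, arXiv:1511.02664.

[MS] C. C. Moore and K. Schmidt, Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson, *Proc. London Math. Soc.* 40 (1980).

[NS] B. Nica and J. Špakula, Strong hyperbolicity, *Groups Geom. Dyn.* 10 (2016).

[Pa] P. Pansu, Cohomologie $L^p$ des variétés à courbure négative, cas du degré 1, *Rend. Sem. Mat. Univ. Politec. Torino*, special issue (1989).

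[PST] S. Pigola, A. G. Setti and M. Troyanov, The connectivity at infinity of a manifold and $L^{q,p}$-Sobolev inequalities, arXiv:1007.1761.

[Ro] T. Roblin, Ergodicité et équidistribution en courbure négative, *Mém. Soc. Math. Fr.* 95 (2003).

[Sh] Y. Shalom, Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group, *Ann. of Math.* 152 (2000); arXiv:math/0007204.

[Su1] D. Sullivan, Discrete conformal groups and measurable dynamics, *Bull. Amer. Math. Soc.* 6 (1982).

[Su2] D. Sullivan, Related aspects of positivity in Riemannian geometry, *J. Differential Geom.* 25 (1987).

[To] P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, *J. Differential Equations* 51 (1984).

[Tr] N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, *Comm. Pure Appl. Math.* 20 (1967).

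[Yu] C. Yue, Dimension and rigidity of quasi-Fuchsian representations, *Ann. of Math.* 143 (1996).
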